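\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[The free boundary for stable operators]{Global structure of the free boundary in obstacle problems for stable operators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the parabolic obstacle problem for the fractional Laplacian, and for general symmetric stable operators of any order $2s\in(0,2)$. For every smooth compactly supported obstacle, we prove that the whole free boundary is the graph $t=\tau(x)$ of a semiconcave $C^1$ function. The singular points, which are the critical points of $\tau$, are covered by countably many Lipschitz hypersurfaces of $\R^n$, except for points of infinite order. These occur only at a set of times of Hausdorff dimension zero. It follows that, for $n\leq3$, there are no singular points at almost every time.

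For $s\geq\frac12$, only the regular part of the free boundary had been understood. The proof uses no monotonicity formula. It also gives generic regularity in the plane for the stationary problem, for all these operators.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{The obstacle problem for stable operators}
Let $s\in(0,1)$ and
\[Lu(x)=\mathrm{PV}\int_{\R^n}\bigl(u(x)-u(x+z)\bigr)K(z)\,dz,\]
where, throughout the paper,
\begin{equation}\label{K}
K\in C^\infty(\R^n\setminus\{0\})\ \text{ is positive, even, and homogeneous of degree $-n-2s$.}
\end{equation}
Then $-L$ generates a symmetric stable L\'evy process. Radial kernels give multiples of $(-\Delta)^s$. Given an obstacle $\varphi\in C_c^\infty(\R^n)$, $\varphi\not\equiv0$, we study the bounded solution of
\begin{equation}\label{par}
\left\{\begin{array}{ll}
\min\{\partial_tu+Lu,\ u-\varphi\}=0&\text{in }\R^n\times(0,\infty),\\
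u(\cdot,0)=\varphi&\text{in }\R^n,
\end{array}\right.
\end{equation}
and, for $n\geq2$ and $\lambda>0$, the solution of the stationary problem
\begin{equation}\label{ell}
\min\{Lu_\lambda,\ u_\lambda-(\varphi-\lambda)\}=0\quad\text{in }\R^n,\qquad \lim_{|x|\to\infty}u_\lambda(x)=0.
\end{equation}
These problems model American options, with finite and infinite maturity respectively, on assets driven by a jump process. The contact set is the exercise region. The basic question is to describe its boundary, the free boundary.

\subsection{Known results}
In both problems the free boundary is a $C^{1,\alpha}$ hypersurface near the so-called regular points. The difficulty lies in the remaining points.
\smallskip

$\bullet$ {\bf The stationary case.}
For $L=(-\Delta)^s$, regular points were studied in \cite{CSS}. Barrios, Figalli, and Ros-Oton \cite{BFR} described the whole free boundary under the assumption $\Delta\varphi\leq0$ in $\{\varphi>0\}$: all other points are quadratic and lie on $C^1$ manifolds. Focardi and Spadaro \cite{FS} later proved rectifiability at all points of finite order, for general obstacles. For $n\leq3$ and almost every $\lambda$, all free boundary points of \eqref{ell} are regular \cite{FR,FT,CC}.

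These results depend on the extension problem and on Almgren-type formulas, which are not available for general kernels. For such kernels the regular points are understood \cite{CRS,FRS23,AR}, but to our knowledge there is no generic regularity result. See \cite[Chapter 4]{FRbook} for an account.
\smallskip

$\bullet$ {\bf The parabolic case.}
No Almgren-type formula is known for \eqref{par}, even when $L=(-\Delta)^s$. The regularity of solutions was first studied in \cite{CF}. Regular points were treated in \cite{BFRpar} for the fractional Laplacian with $s>\frac12$, and in \cite{FRS23} for stable operators with $s\geq\frac12$. At the other points, these works give an upper bound on the growth of $u-\varphi$, but no description of the free boundary.

When $s<\frac12$ the time derivative dominates at small scales. In this range, Ros-Oton and Torres-Latorre \cite{RT} proved that the free boundary is a $C^{1,\alpha}$ graph over $x$. They also showed that, at almost every time, its singular part has dimension at most $n-1-\alpha$, for a small $\alpha>0$.

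For the classical Stefan problem, the free boundary is smooth at almost every time when $n\leq3$, by a theorem of Figalli, Ros-Oton, and Serra \cite{FRS24}. See \cite{CCT} for the thin Stefan problem.

\subsection{Statement of the results}
The aim of this paper is to describe the whole free boundary of \eqref{par}, for all $s\in(0,1)$ and with no sign condition on the obstacle. Since $u$ is nondecreasing in time, the contact set is determined by
\[\tau(x):=\inf\{t>0:\ u(x,t)>\varphi(x)\}\in[0,\infty].\]
We set $U:=\{0<\tau<\infty\}$ and $\Gamma_t:=\partial\{u(\cdot,t)>\varphi\}\subset\R^n$.

\begin{thm}\label{thm1}
Let $u$ solve \eqref{par}. Then $\tau:\R^n\to[0,\infty]$ is continuous, and the free boundary in $\R^n\times(0,\infty)$ is the graph of $\tau$ over $U$. The function $\tau$ is locally semiconcave and of class $C^1$ in $U$. Near each point where $\nabla\tau\neq0$, it is of class $C^{1,\alpha}$ for some $\alpha>0$.
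\end{thm}

Thus $\Gamma_t\subset\{\tau=t\}$ is a $C^{1,\alpha}$ hypersurface away from the \emph{singular set}
\[\Sigma:=\{x\in U:\ \nabla\tau(x)=0\},\qquad \Sigma_t:=\Sigma\cap\{\tau=t\}.\]
Our main result describes this set.

\begin{thm}\label{thm2}
Let $u$ solve \eqref{par}. Then $\Sigma=\Sigma^1\cup\Sigma^\infty$, where $\Sigma^1$ is covered by countably many Lipschitz hypersurfaces of $\R^n$, and $\tau-\tau(x_0)$ vanishes to infinite order at every $x_0\in\Sigma^\infty$. Moreover:
\begin{itemize}
\item[(a)] $\tau(\Sigma^\infty)$ has Hausdorff dimension zero;
\item[(b)] if $n\geq2$, the set of singular times satisfies $\HH^{\frac{n-1}2}(\tau(\Sigma))=0$;
\item[(c)] if $n\geq3$, then $\HH^{n-3}(\Sigma_t)=0$ for almost every $t>0$.
\end{itemize}
In particular, if $n\leq3$ then for almost every $t>0$ we have $\Sigma_t=\emptyset$, and $\Gamma_t$ is locally a $C^{1,\alpha}$ hypersurface.
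\end{thm}

By (a), $\Gamma_t$ is countably $(n-1)$-rectifiable outside a set of times of dimension zero. For the fractional Laplacian and analytic obstacles, no time has to be excluded.

\begin{cor}\label{cor}
Let $L=(-\Delta)^s$, and assume that $\varphi\geq0$ is real analytic in $\{\varphi>0\}$. Then $\Gamma_t$ is countably $(n-1)$-rectifiable for every $t>0$.
\end{cor}

The method also applies to the stationary problem.

\begin{thm}\label{thm3}
Let $n\geq2$ and let $u_\lambda$ solve \eqref{ell}. For almost every $\lambda>0$, the free boundary $\partial\{u_\lambda=\varphi-\lambda\}$ has finite $\HH^{n-1}$ measure, and it is a $C^\infty$ hypersurface outside a closed set of zero $\HH^{n-2}$ measure. In particular, if $n=2$ it is a finite union of disjoint smooth closed curves.
\end{thm}

For $n=2$ this is the analogue, for all kernels \eqref{K}, of Monneau's theorem \cite{Mon} on Schaeffer's conjecture. We do not know whether singular times are negligible in \eqref{par} when $n\geq4$, or singular values of $\lambda$ in \eqref{ell} when $n\geq3$ and $K$ is general.
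\smallskip

The key ingredient is the semiconcavity of $\tau$. Semiconvexity of the \emph{solution} is well known \cite{CF,BFRpar}, but it says little about the contact set. We divide the gain of each stopping rule by its expected duration, as in the definition of the Gittins index \cite{Git,Kar}. After rescaling the time horizon, this expresses $\{u>\varphi\}$ as the positivity set of a supremum of uniformly smooth functions.

At a singular point we then prove an alternative. If $\partial_tu$ vanishes slowly, a second variation shows that $\tau$ is very concave in an open cone of directions. If it vanishes fast, the time derivative dominates, as it does in \cite{RT} when $s<\frac12$, and we can expand to any order. Finally, we count singular times with a covering argument as in \cite{Bates,Mon,FRS20}.
\smallskip

Section~\ref{sec-prel} contains preliminary facts. In Section~\ref{sec-semi} we prove semiconcavity, and in Section~\ref{sec-reg} we deduce Theorem~\ref{thm1}. Singular points are studied in Section~\ref{sec-sing}. In Section~\ref{sec-sard} we prove Theorem~\ref{thm2} and Corollary~\ref{cor}, and in Section~\ref{sec-ell} we prove Theorem~\ref{thm3}.

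\section{Preliminaries}\label{sec-prel}

\subsection{Optimal stopping}
Let $u$ solve \eqref{par}, and set
\[v:=u-\varphi,\qquad F:=-L\varphi,\qquad D:=\{v>0\},\qquad \PP:=\partial_t+L.\]
By \eqref{K} we have
\begin{equation}\label{F}
|D^kF(x)|\leq C_k(1+|x|)^{-n-2s-k}\qquad\forall\,k\geq0.
\end{equation}
Since $\int F=0$ and $F\not\equiv0$, the function $F$ is positive somewhere.

Let $(X_q)_{q\geq0}$ be the L\'evy process with generator $-L$ and $X_0=0$. It is self-similar: $(X_{tq})_q$ and $(t^{1/2s}X_q)_q$ have the same law. The density $p_\sigma$ of $X_\sigma$ satisfies (see \cite{CK})
\begin{equation}\label{heat}
p_\sigma(z)\asymp\sigma\bigl(\sigma^{1/2s}+|z|\bigr)^{-n-2s}.
\end{equation}
For a stopping time $\theta$ we write
\[J_\theta(x):=\E\int_0^\theta F(x+X_q)\,dq.\]
We recall the standard facts of optimal stopping \cite{PS}. First,
\begin{equation}\label{stop}
v(x,t)=\sup_{\theta\leq t}J_\theta(x).
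\end{equation}
The supremum is attained at $\theta^*=\theta^*(x,t)$, the first $q$ such that $v(x+X_q,t-q)=0$. Second, for stopping times $S\leq\theta\leq t$,
\begin{equation}\label{dpp}
J_\theta(x)\leq J_S(x)+\E\,v(x+X_S,t-S)\leq v(x,t),
\end{equation}
and the last inequality is an equality if $S\leq\theta^*$. Hence $v$ is Lipschitz and nondecreasing in $t$, and $\tau=0$ in $\{F>0\}$. Also, $\PP v\geq F$ in $\R^n\times(0,\infty)$, with equality in $D$.

Differential inequalities are meant in the sense of distributions. For bounded continuous functions they then hold in the viscosity sense too, by mollification.

\subsection{Regular points}
We shall use the following consequence of the main results of \cite{RT} (for $s<\frac12$) and \cite{FRS23} (for $s\geq\frac12$). See also \cite{CF,BFRpar}.

\begin{thm}[\cite{RT,FRS23}]\label{known}
We have $v\in C^1(\R^n\times(0,\infty))$. Each point $(x_0,t_0)\in\partial D$ with $t_0>0$ satisfies one of the following:
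\begin{itemize}
\item[(i)] near $(x_0,t_0)$, $\partial D$ is a $C^{1,\alpha}$ hypersurface of $\R^{n+1}$, for some $\alpha>0$;
\item[(ii)] $s\geq\frac12$, and $v(x,t_0)=O(|x-x_0|^{1+\gamma})$ for some $\gamma>s$. If $s=\frac12$, this holds for every $\gamma<1$.
\end{itemize}
\end{thm}

Set $w:=\partial_tv$. Then $0\leq w\leq\|F\|_{L^\infty}$, and $w$ and $\nabla v$ vanish outside $D$. Inside $D$ they solve $\PP w=0$ and $\PP\nabla v=\nabla F$.

Apply \eqref{dpp} at $(x,t)$ and at $(x,t-\eps)$, with $S=\min\{\sigma,\theta^*(x,t)\}$. Subtracting, dividing by $\eps$, and letting $\eps\downarrow0$, we get
\begin{equation}\label{sub}
w(x,t)\leq\int_{\R^n}p_\sigma(x-y)\,w(y,t-\sigma)\,dy\qquad\text{for }0<\sigma<t.
\end{equation}
Also, $v(\cdot,t)\geq J_{\theta^*(x,t)}$, with equality at $x$. Therefore $\nabla v(x,t)=\nabla J_{\theta^*}(x)$, and
\begin{equation}\label{semiconvex}
v(x+h,t)\geq v(x,t)+h\cdot\nabla v(x,t)-C|h|^2\,\E\theta^*(x,t)\qquad\forall\,h\in\R^n.
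\end{equation}

\subsection{A maximum principle}
The next lemma is a version of a standard tool for proving directional monotonicity; compare with \cite{CSS,CRS}. It requires no regularity of $D$.

\begin{lem}\label{pos}
There are $c_0,C_0>0$, depending only on $L$, with the following property. Let $0<T<t_1<t_2$, and set
\[O:=B_r(x_1)\times(t_1-T,t_2),\qquad \mathsf k(y):=(r+|y-x_1|)^{-n-2s}.\]
Let $z$ be bounded and continuous in $\R^n\times[t_1-T,t_2]$, let $g$ be continuous, and let $M\geq0$. Assume that
\[z\geq-M\ \text{ in }O,\qquad z\geq0\ \text{ in }O\setminus D,\qquad\PP z\geq g\ \text{ in }O\cap D,\]
and that, at every $(x,t)\in O\cap D$,
\[g(x,t)+c_0\int z^+(y,t)\,\mathsf k(y)\,dy>C_0\Bigl(\frac{M}{r^{2s}}+\frac MT+\int z^-(y,t)\,\mathsf k(y)\,dy\Bigr).\]
Then $z(x_1,t)\geq0$ for all $t\in[t_1,t_2]$.
\end{lem}

\begin{proof}
Fix a smooth $\psi_0:\R^n\to[0,1]$ with $\psi_0(0)=0$ and $\psi_0=1$ outside $B_{1/2}$. Set
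\[\psi(x,t):=\psi_0\Bigl(\frac{x-x_1}{r}\Bigr)+\frac{(t_1-t)_+^2}{T^2},\]
so that $|\PP\psi|\leq C(r^{-2s}+T^{-1})$ in $O$.

Suppose that $z(x_1,t')<0$ for some $t'\in[t_1,t_2)$. Then $Z:=z+M\psi$ has a negative minimum over $\overline{B_r(x_1)}\times[t_1-T,t']$. It is attained at a point $(x,t)\in D$ with $x\in B_{r/2}(x_1)$ and $t>t_1-T$.

For $y\in B_r(x_1)$ we have $Z(y,t)-Z(x,t)\geq z^+(y,t)$ and $K(y-x)\geq c\,\mathsf k(y)$. For $y\notin B_r(x_1)$ we have $Z(y,t)-Z(x,t)\geq z(y,t)$ and $K(y-x)\asymp\mathsf k(y)$. Hence the viscosity inequality at $(x,t)$ gives
\[g(x,t)-CM(r^{-2s}+T^{-1})\leq-c\int z^+\mathsf k+C\int z^-\mathsf k,\]
which contradicts the assumption.
\end{proof}

\section{Semiconcavity}\label{sec-semi}

We first show that extra time improves every stopping rule by an amount proportional to its expected duration.

\begin{lem}\label{gain}
For all $R,T>0$ there is $c>0$ such that the following holds. If $|x|\leq R$, $F(x)\leq0$, and $t,\eps>0$ satisfy $t+\eps\leq T$, then
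\begin{equation}\label{key}
v(x,t+\eps)\geq J_\theta(x)+c\,\eps\,\E\theta\qquad\text{for every stopping time }\theta\leq t.
\end{equation}
In particular,
\begin{equation}\label{wlow}
w(x,t)\geq c\,\E\theta^*(x,t).
\end{equation}
\end{lem}

\begin{proof}
Fix a ball $B_*=B_{\rho}(x_*)$ such that $F>0$ in $\overline{B_{2\rho}(x_*)}$. For small $\eps$, the nonnegative function $v(\cdot,\cdot+\eps)-v$ is annihilated by $\PP$ in $B_{2\rho}(x_*)\times(0,\infty)$. At time $0$ it is at least $c\eps$ in this ball, by \eqref{stop} with $\theta=\eps$. Starting from $B_*$, the process stays in $B_{2\rho}(x_*)$ up to time $T$ with probability bounded below. Therefore
\begin{equation}\label{source}
w\geq c>0\qquad\text{in }B_*\times(0,T].
\end{equation}

Fix $\chi\in C_c^\infty(B_*)$ with $0\leq\chi\leq1$ and $\chi\not\equiv0$. Let $S_0$ be the exit time of $X$ from $B_{\rho/2}$, and let $S:=\min\{\theta,S_0\}$. By \eqref{dpp} and \eqref{source},
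\begin{align*}
v(x,t+\eps)&\geq J_S(x)+\E\,v(x+X_S,t+\eps-S)\\
&\geq J_S(x)+\E\,v(x+X_S,t-S)+c\,\eps\,\E\chi(x+X_S)\\
&\geq J_\theta(x)+c\,\eps\,\E\chi(x+X_S).
\end{align*}
Since $F(x)\leq0$, the ball $B_{\rho/2}(x)$ is disjoint from $B_*$. Thus $-L\chi\geq c$ in $B_{\rho/2}(x)$, and Dynkin's formula gives $\E\chi(x+X_S)\geq c\,\E S$.

Next, apply Dynkin's formula to a smooth nonnegative function that vanishes at $0$ and equals $1$ outside $B_{\rho/2}$. This gives $\Prob(S_0\leq\theta)\leq C\,\E S$, and hence
\[\E\theta\leq\E S+T\,\Prob(S_0\leq\theta)\leq C\,\E S.\]
This proves \eqref{key}. Taking $\theta=\theta^*$ and letting $\eps\downarrow0$, we get \eqref{wlow}.
\end{proof}

\begin{prop}\label{semiconcave}
The function $\tau:\R^n\to[0,\infty]$ is continuous, and it is locally semiconcave in $U$. Moreover, if $\tau$ is differentiable at $x_0\in U$ and $\nabla\tau(x_0)=0$, then
\begin{equation}\label{ratio}
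|\nabla v(x_0,t)|=o\bigl(w(x_0,t)\bigr)\qquad\text{as }t\downarrow\tau(x_0).
\end{equation}
\end{prop}

\begin{proof}
Define
\[\Psi(x,t):=\sup\Bigl\{\frac{J_\theta(x)}{\E\theta}:\ \theta\leq t,\ \E\theta>0\Bigr\},\]
so that $D=\{\Psi>0\}$. By self-similarity, $\Psi$ is the supremum of the functions
\[G_\theta(x,t):=\frac1{\E\theta}\,\E\int_0^\theta F\bigl(x+t^{1/2s}X_q\bigr)\,dq,\qquad\theta\leq1,\quad\E\theta>0.\]
By \eqref{F}, each derivative of $(x,t)\mapsto F(x+t^{1/2s}y)$ is locally bounded in $\R^n\times(0,\infty)$, uniformly in $y$. Hence the closure $\mathcal G$ of $\{G_\theta\}$ in $C^\infty_{\rm loc}(\R^n\times(0,\infty))$ is compact. It follows that $\Psi=\max_{G\in\mathcal G}G$ is continuous.

If $v(x,t)=0$ and $t>0$, then $F(x)\leq0$, and \eqref{key} yields
\begin{equation}\label{strict}
\Psi(x,t-\eps)\leq-c\,\eps\qquad\forall\,\eps\in(0,t),
\end{equation}
with $c>0$ uniform for bounded $(x,t)$. Thus $\Psi(x,t)<0$ for $0<t<\tau(x)$, and $\Psi(x,t)>0$ for $t>\tau(x)$. This shows that $\tau$ is continuous, and that $\Psi(x,\tau(x))=0$ for $x\in U$.

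Let $x_0$ vary in a compact subset of $U$, and set $t_0:=\tau(x_0)$. Take any $G\in\mathcal G$ with $G(x_0,t_0)=0$. Since $G\leq\Psi$, \eqref{strict} gives $\partial_tG(x_0,t_0)\geq c$. By the implicit function theorem, $\{G=0\}$ is the graph of a function $g$ near $x_0$. The size of the neighborhood and the $C^2$ norm of $g$ are controlled uniformly. Just above this graph we have $\Psi\geq G>0$, so
\begin{equation}\label{touch}
\tau\leq g\quad\text{near }x_0,\qquad\tau(x_0)=g(x_0).
\end{equation}
Hence $\tau$ is locally semiconcave.

Finally, assume that $\nabla\tau(x_0)=0$. For $t>t_0$, let $G^t\in\mathcal G$ be the function associated with the rescaling of $\theta^*=\theta^*(x_0,t)$. Then
\[G^t(x_0,t)=\frac{v(x_0,t)}{\E\theta^*}>0,\qquad\nabla_xG^t(x_0,t)=\frac{\nabla v(x_0,t)}{\E\theta^*}.\]
Any limit $G$ of $G^t$ as $t\downarrow t_0$ satisfies $G(x_0,t_0)=0$. By \eqref{touch}, the corresponding $g$ has $\nabla g(x_0)=0$, that is, $\nabla_xG(x_0,t_0)=0$. Therefore $|\nabla v(x_0,t)|=o(\E\theta^*)$, and \eqref{ratio} follows from \eqref{wlow}.
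\end{proof}

\section{Regular points and proof of Theorem \ref{thm1}}\label{sec-reg}

We now show that a nonzero supergradient of $\tau$ forces $v$ to grow fast.

\begin{lem}\label{growth}
Let $s\geq\frac12$ and $x_0\in U$, and let $p\neq0$ be a supergradient of $\tau$ at $x_0$. Then there are $\gamma\in(s,1)$ and $c>0$ such that
\[v\bigl(x_0-rp/|p|,\tau(x_0)\bigr)\geq c\,r^{1+\gamma}\qquad\text{for all small }r>0.\]
If $s>\frac12$, any $\gamma\in(s,1)$ is allowed.
\end{lem}

\begin{proof}
Let $t_0:=\tau(x_0)$. For $N$ large, set $\delta:=|p|^2/(8N)$ and
\[\psi(x,t):=t-t_0-p\cdot(x-x_0)-N|x-x_0|^2,\qquad Q:=\{\psi>0,\ |t-t_0|<\delta\}.\]
The time slices of $Q$ are balls of radius comparable to $|p|/N$. On their boundaries, $|\nabla_x\psi|\geq|p|/2$. By semiconcavity we can fix $N$ so large that $Q\subset D$ and the projection of $Q$ on $\R^n$ is compactly contained in $U$.

For $\gamma\in(s,2s)$ and $|e|=1$ we have
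\[L(x\cdot e)_+^\gamma=-c_\gamma(e)\,(x\cdot e)^{\gamma-2s}\qquad\text{in }\{x\cdot e>0\}.\]
Here $c_\gamma(e)>0$, and $c_\gamma(e)\to\infty$ as $\gamma\uparrow2s$, uniformly in $e$.

Consider a point of $Q$ at spatial distance $d$ from $\{\psi=0\}$, and let $e:=\nabla_x\psi/|\nabla_x\psi|$. Rescaling by $d$ and using dominated convergence, we find that, as $d\to0$,
\[L\psi_+^\gamma=-\bigl(c_\gamma(e)+o(1)\bigr)|\nabla_x\psi|^\gamma d^{\gamma-2s},\qquad\partial_t\psi_+^\gamma=\bigl(\gamma+o(1)\bigr)|\nabla_x\psi|^{\gamma-1}d^{\gamma-1}.\]
The sum is negative for small $d$ if $s>\frac12$. The same is true if $s=\frac12$ and $\gamma<1$ is close enough to $1$. Hence $b:=(t-t_0+\delta)\psi_+^\gamma$ satisfies $\PP b\leq C$ in $Q$.

The function $b$ vanishes where $(x+X_q,t-q)$ leaves $Q$, and this happens no later than $\theta^*$. Dynkin's formula and \eqref{wlow} thus give $b\leq C\,\E\theta^*\leq Cw$ in $Q$. We conclude by integrating in time at the point $x_0-rp/|p|$.
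\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
By Proposition~\ref{semiconcave}, $\tau$ is continuous, $D=\{t>\tau(x)\}$, and $\tau$ is locally semiconcave in $U$. In particular it is locally Lipschitz there.

Let $x_0\in U$, and suppose first that $\tau$ has a nonzero supergradient at $x_0$. By Lemma~\ref{growth}, alternative (ii) of Theorem~\ref{known} fails. So the graph of $\tau$ is a $C^{1,\alpha}$ hypersurface near $(x_0,\tau(x_0))$. Since $\tau$ is Lipschitz, it is $C^{1,\alpha}$ near $x_0$.

Otherwise the superdifferential at $x_0$ is $\{0\}$, and by semiconcavity $\tau$ is differentiable at $x_0$. Thus $\tau$ is differentiable at every point of $U$. A semiconcave function with this property is $C^1$ \cite[Section 3.3]{CS}.
\end{proof}

\section{Singular points}\label{sec-sing}

Let $\Sigma^1$ be the set of points $x_0\in\Sigma$ for which there are a nonempty open cone $\mathcal C$ and a radius $\rho>0$ such that
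\[\Sigma\cap\bigl(x_0+(\mathcal C\cap B_\rho)\bigr)\subset\{x_0\}.\]
Set $\Sigma^\infty:=\Sigma\setminus\Sigma^1$. The goal of this section is the following result.

\begin{prop}\label{alternative}
Let $x_0\in\Sigma^\infty$ and $t_0:=\tau(x_0)$. Then $\tau-t_0$ and $v(\cdot,t_0)$ vanish to infinite order at $x_0$. Moreover, for every multi-index $\nu$,
\begin{equation}\label{moments}
a_\nu:=\partial^\nu F(x_0)+\int_{\R^n}v(y,t_0)\,(\partial^\nu K)(x_0-y)\,dy=0.
\end{equation}
\end{prop}

Throughout this section we assume that $x_0=0\in\Sigma$, and we write $t_0:=\tau(0)$. Constants may depend on this point, but not on the small parameters $r$ and $h$.

Fix $r_0\in(0,1)$ and $C_1>0$ such that $t_0/2<\tau<2t_0$ in $B_{r_0}$ and
\begin{equation}\label{sc}
\tau(y)\leq\tau(x)+\nabla\tau(x)\cdot(y-x)+C_1|y-x|^2\qquad\forall\,x,y\in B_{r_0}.
\end{equation}
By \eqref{semiconvex} and \eqref{wlow}, for all $x,h\in\R^n$ and $t\leq3t_0$,
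\begin{equation}\label{Y}
\begin{split}
Y_h(x,t)&:=v(x+h,t)-v(x,t)-h\cdot\nabla v(x,t)\\
&\geq-C|h|^2\bigl(w(x,t)+\mathbf 1_{\{|x|\geq r_0\}}\bigr).
\end{split}
\end{equation}
Fix an exponent $\kappa$ with
\[2s<\kappa<1+s,\]
and set
\[W(r):=\sup\bigl\{w(x,t):\ |x|\leq r,\ 0<t\leq t_0\bigr\}.\]
We distinguish two cases, according to whether $W(r)/r^\kappa$ is bounded.

\subsection{Slow decay of the time derivative}

\begin{lem}\label{slow}
If $\limsup_{r\downarrow0}W(r)/r^\kappa=\infty$, then $0\in\Sigma^1$.
\end{lem}

\begin{proof}
By \eqref{sc}, every $h\in\Sigma\cap B_{r_0}$ satisfies $\tau(h)\geq t_0-C_1|h|^2$. So it is enough to prove that
\begin{equation}\label{dip}
\tau(h)\leq t_0-2C_1|h|^2\qquad\text{for all small $h$ in some open cone.}
\end{equation}
There are arbitrarily small $r$ such that $a:=W(r)/r^\kappa\geq1$ and $W(R)\leq2aR^\kappa$ for all $R\geq r$. Fix such an $r$. Since $w$ is bounded and continuous, there is $\eps_0>0$, depending on $r$, such that
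\begin{equation}\label{wbound}
w(y,t)\leq Ca\min\{r+|y|,1\}^\kappa\qquad\forall\,y\in\R^n,\ t\leq t_0+\eps_0.
\end{equation}
We set $T:=\eps_1r^\kappa$, where $\eps_1$ is a small constant.
\smallskip

\emph{Step 1: $v$ is already large at time $t_0-T$.}
Take $|y|\leq r$ and $t'\leq t_0$ with $w(y,t')\geq ar^\kappa/2$. Note that $t'>t_0/2>2T$. Apply \eqref{sub} at $(y,t')$, with $\sigma\in[T,2T]$.

By \eqref{heat}, \eqref{wbound}, and $\kappa>2s$, the integral over $\R^n\setminus B_{2r}$ is at most $Ca\sigma$. This is less than $ar^\kappa/4$ if $\eps_1$ is small. Since $p_\sigma\leq Cp_T$, we get
\[ar^\kappa\leq C\int_{B_{2r}}p_T(y-y')\,w(y',t'-\sigma)\,dy'.\]
Integrating over $\sigma\in[T,2T]$ and using that $v$ is monotone in time, we obtain
\begin{equation}\label{V}
\sup_{B_{2r}}v(\cdot,t_0-T)\geq c\,Tar^\kappa\geq c\,ar^{2\kappa}.
\end{equation}

\emph{Step 2: $v$ is very convex in a fixed direction.}
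Let $I:=[t_0-T,t_0+\eps_0]$. By \eqref{Y} and \eqref{wbound}, for a suitable $C$ the function
\[\widetilde v(y,t):=v(y,t)+Car^\kappa|y|^2\]
is convex in $y\in B_{5r}$, for each $t\in I$. Let $V$ be the maximum of $\widetilde v(\cdot,t_0-T)$ over $\overline{B_{2r}}$. It is attained at a point $2re$ with $|e|=1$, where the gradient is a nonnegative multiple of $e$. By convexity and monotonicity in time,
\[\widetilde v(y,t)\geq V\qquad\text{for }y\in B_{5r}\text{ with }y\cdot e\geq2r,\text{ and }t\in I.\]

Let $\delta\in(0,\frac12)$, and reduce $\eps_0$ so that $\eps_0\leq\delta T$. By \eqref{wbound} and \eqref{V}, for $t\in I$ we have $\widetilde v(\cdot,t)\leq CV$ in $B_{2r}$ and $\widetilde v(0,t)\leq C\delta V$. By convexity, $\widetilde v(\cdot,t)\leq C\delta V$ in $B_{2\delta r}$. Fixing $\delta$ small and recalling that $\widetilde v\geq0$, we get
\[\widetilde v(y+3re,t)+\widetilde v(y-3re,t)-2\widetilde v(y,t)\geq V/2\qquad\forall\,y\in B_{2\delta r},\ t\in I.\]

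Let $\chi_0\leq Cr^{-n}$ be a smooth probability density supported in $B_{2\delta r}$, and set
\[\chi(y):=\frac1{9r^2}\int_{-3r}^{3r}(3r-|b|)\,\chi_0(y-be)\,db.\]
Then $\chi\leq Cr^{-n}$ is a smooth probability density supported in $B_{4r}$, and
\[9r^2\,\partial_{ee}\chi=\chi_0(\cdot+3re)+\chi_0(\cdot-3re)-2\chi_0.\]
Since $\kappa<2$, for $r$ small and $t\in I$ this gives
\[\int v(\cdot,t)\,\partial_{ee}\chi\geq\frac{V}{18r^2}-Car^\kappa\geq c\,ar^{2\kappa-2}.\]
Now
\[\int\chi\,Y_h(\cdot,t)=\int v(y,t)\bigl(\chi(y-h)-\chi(y)+h\cdot\nabla\chi(y)\bigr)\,dy.\]
Expanding $\chi$ to second order, we conclude that
\begin{equation}\label{Ylow}
\int\chi\,Y_h(\cdot,t)\geq c\,ar^{2\kappa-2}|h|^2\qquad\forall\,t\in I,
\end{equation}
for all $h$ such that $|h|$ and $\bigl|h/|h|-e\bigr|$ are small enough, depending on $r$.
\smallskip

\emph{Step 3: conclusion.}
For such $h$, set
\[z(x,t):=v\bigl(x+h,t-2C_1|h|^2\bigr)-v(x,t)-h\cdot\nabla v(x,t)-|h|^2w(x,t).\]
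Outside $D$ we have $z\geq0$, while in $D$
\[\PP z\geq F(x+h)-F(x)-h\cdot\nabla F(x)\geq-C|h|^2.\]
By \eqref{wbound}, for $t\in I$ both $|z-Y_h|$ and, using \eqref{Y}, $z^-$ are bounded by
\[Ca|h|^2\min\{r+|x|,1\}^\kappa.\]

We apply Lemma~\ref{pos} in $B_r\times(t_0-T,t_0+\eps_0)$, with $M=Car^\kappa|h|^2$. Since $\kappa>2s$ and $T=\eps_1r^\kappa$, the right-hand side of its hypothesis is at most $Ca|h|^2$. On the other hand, \eqref{Ylow} gives
\[\int z^+\mathsf k\geq c\,r^{-2s}\int\chi z\geq c\,ar^{2\kappa-2-2s}|h|^2.\]
As $\kappa<1+s$, the hypothesis holds if $r$ was chosen small enough. Hence $z(0,t)\geq0$ for $t\in[t_0,t_0+\eps_0]$, that is,
\[v\bigl(h,t-2C_1|h|^2\bigr)\geq v(0,t)+h\cdot\nabla v(0,t)+|h|^2w(0,t).\]
By \eqref{ratio}, for fixed $h$ the right-hand side is positive when $t>t_0$ is close to $t_0$. Letting $t\downarrow t_0$, we obtain \eqref{dip}.
\end{proof}

\subsection{Fast decay of the time derivative}
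From now on we assume that
\begin{equation}\label{fast}
W(r)\leq Cr^\kappa\qquad\forall\,r>0.
\end{equation}
For $\beta\geq\kappa$, we consider the property
\begin{equation}\tag{$H_\beta$}
|\tau(x)-t_0|\leq C|x|^\beta\qquad\text{for $x$ near }0.
\end{equation}

\begin{lem}\label{start}
Assume \eqref{fast}. Then $(H_\kappa)$ holds. Moreover, if $(H_\beta)$ holds, then for $t\leq3t_0$
\begin{equation}\label{vw}
w(x,t)\leq C\bigl(|x|^\beta+(t-t_0)_+\bigr),\qquad v(x,t)\leq C\bigl(|x|^\beta+(t-t_0)_+\bigr)^2.
\end{equation}
\end{lem}

\begin{proof}
The upper bound on $\tau$ in $(H_\kappa)$ follows from \eqref{sc}. For the lower bound, let $r:=|y|$ be small and $A:=t_0-\tau(y)$. We may assume that $A\geq2C_1r^2$. By \eqref{sc}, we then have $\tau\leq t_0-A/2$ in one half of $B_r(y)$, hence in a ball $B_{r/2}(y')$ with $|y'|\leq2r$.

It follows that $\theta^*(y',t_0)$ is at least the minimum of $A/2$ and the exit time of $X$ from $B_{r/2}$. By scaling and \eqref{wlow},
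\[c\min\{A,r^{2s}\}\leq\E\theta^*(y',t_0)\leq CW(2r)\leq Cr^\kappa.\]
Since $\kappa>2s$, this gives $A\leq Cr^\kappa$.

It suffices to prove \eqref{vw} for small $r:=|x|>0$. By $(H_\beta)$, $w$ vanishes in $B_{2r}$ up to a time $t'=t_0-Cr^\beta$. For $t>t'$, \eqref{sub}, \eqref{heat}, and \eqref{fast} give
\[w(x,t)\leq C(t-t')\int_{|y|>2r}\frac{w(y,t')}{|y|^{n+2s}}\,dy\leq C(t-t').\]
The bound on $v$ follows by integrating in time.
\end{proof}

\begin{lem}\label{improve}
Assume \eqref{fast} and $(H_\beta)$, and suppose that $0\notin\Sigma^1$. Then $a_\nu=0$ for all $|\nu|\leq\beta$, and $(H_{\beta'})$ holds with
\[\beta':=\min\bigl\{\lfloor\beta\rfloor+1,\ \beta+\eta\bigr\},\qquad\eta:=\frac{\kappa-2s}{2}.\]
\end{lem}

\begin{proof}
Note that $\beta<\beta'<2\beta-2s$. By \eqref{vw}, the integrals in \eqref{moments} converge for $|\nu|\leq\beta$. We set
\[P(x):=\sum_{|\nu|\leq\beta}\frac{a_\nu}{\nu!}\,x^\nu.\]

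\emph{Step 1: localization.}
Let $\zeta_r=\zeta(\cdot/r)$, where $\zeta\in C_c^\infty(B_3)$, $0\leq\zeta\leq1$, and $\zeta=1$ in $B_2$. For small $r$ define
\[v_r:=\zeta_rv,\qquad f_r(x,t):=F(x)+\int\bigl(1-\zeta_r(y)\bigr)v(y,t)\,K(x-y)\,dy.\]
For $x\in B_r$ we have $\PP v_r\geq f_r$, with equality in $D$.

Fix $N\geq1$ such that $|\tau-t_0|\leq Nr^\beta/2$ in $B_{3r}$ for all small $r$. By \eqref{source} and \eqref{vw}, in $B_r\times(0,t_0+Nr^\beta]$ we have
\begin{equation}\label{ft}
c\leq\partial_tf_r\leq C,\qquad|\nabla\partial_tf_r|\leq Cr^{\eta-1}.
\end{equation}
Also by \eqref{vw},
\[\bigl|\partial^\nu f_r(0,t_0)-a_\nu\bigr|\leq Cr^{2\beta-2s-|\nu|}\qquad\text{for }|\nu|\leq\beta,\]
and the spatial derivatives of $f_r(\cdot,t_0)$ of order $\lfloor\beta\rfloor+1$ are bounded by $Cr^{\beta'-\lfloor\beta\rfloor-1}$ in $B_r$. Taylor's formula and \eqref{ft} then give, for $x\in B_r$ and $|t-t_0|\leq Nr^\beta$,
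\begin{equation}\label{taylor}
|f_r(x,t_0)-P(x)|\leq Cr^{\beta'},\qquad|\nabla f_r(x,t)-\nabla P(x)|\leq Cr^{\beta'-1}.
\end{equation}
Finally, use \eqref{Y} with $|h|=r$ and $h$ in the direction of $\nabla v$. Together with \eqref{vw}, this shows that for $t\leq t_0+Nr^\beta$
\begin{equation}\label{vr}
v_r\leq Cr^{2\beta},\qquad\partial_tv_r\leq Cr^\beta,\qquad|\nabla v_r|\leq C\bigl(r^{2\beta-1}+r^{\beta+1}\bigr).
\end{equation}

\emph{Step 2: $P$ is constant.}
Suppose not, and let $P_k$ be the nonzero homogeneous part of $P$ of lowest degree $k\geq1$. Thus $k\leq\beta$. Choose unit vectors $e_0,e$ with $\partial_eP_k(e_0)>0$.

By \eqref{taylor}, there are $\delta,c_1>0$ such that, for all small $r$,
\[\partial_ef_r\geq2c_1r^{k-1}\qquad\text{in }B_{2\delta r}(re_0/2)\times\bigl\{|t-t_0|\leq Nr^\beta\bigr\}.\]
Let $z:=\partial_ev_r-c_2r^{k-1}\partial_tv_r$, with $c_2>0$ small. Given $x_1\in B_{\delta r}(re_0/2)$, set
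\[O:=B_{\delta r}(x_1)\times(t_0/4,\,t_0+Nr^\beta).\]
Then $z=0$ outside $D$. Points of $O\cap D$ satisfy $|t-t_0|\leq Nr^\beta$, so \eqref{ft} gives $\PP z\geq c_1r^{k-1}$ in $O\cap D$. Moreover, by \eqref{vr}, for $t\leq t_0+Nr^\beta$ we have
\[r^{-2s}|z|\leq C\bigl(r^{2\beta-1-2s}+r^{\beta+1-2s}+r^{k-1+\beta-2s}\bigr)=o(r^{k-1}),\]
because $\beta\geq k$, $\beta>2s$, and $s<1$.

Lemma~\ref{pos}, with $t_1=t_0/2$ and $T=t_0/4$, therefore shows that
\[\partial_ev\geq c_2r^{k-1}\partial_tv\qquad\text{in }B_{\delta r}(re_0/2)\times[t_0/2,\,t_0+Nr^\beta].\]
So $v$ is nondecreasing in the direction $(e,-c_2r^{k-1})$ in this set, which contains the graph of $\tau$ over $B_{\delta r}(re_0/2)$. Hence $\partial_e\tau\leq-c_2r^{k-1}<0$ in that ball. This holds for all small $r$, so $0\in\Sigma^1$, a contradiction.
\smallskip

\emph{Step 3: conclusion.}
For small $r$ and $0<t\leq t_0+Nr^\beta$, we have the following two implications.
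\begin{itemize}
\item[(1)] If $x\in B_r$ and $f_r(x,t)>0$, then $v(x,t)>0$.
\item[(2)] If $f_r(\cdot,t)\leq-r^{\beta'}$ in $B_r$, then $v(\cdot,t)=0$ in $B_{r/2}$.
\end{itemize}
Indeed, at a zero of $v$ the function $v_r$ has a global minimum. There $\PP v_r\geq f_r$ forces $f_r\leq0$, which proves (1). In (2) we may assume $t>t_0/2$, and by \eqref{ft} the hypothesis also holds at all earlier times. Apply Lemma~\ref{pos} to $z=-v_r$ in balls of radius $r/2$, with $t_1=t_0/2$, $T=t_0/4$, $g=r^{\beta'}$, and $M=Cr^{2\beta}$. Since $r^{2\beta-2s}=o(r^{\beta'})$, this gives (2).

If the constant $P$ were positive, (1) and \eqref{taylor} would give $v(0,t_0)>0$. If it were negative, (2), \eqref{ft}, and \eqref{taylor} would give $v(0,t_0+r^\beta)=0$. Both contradict $\tau(0)=t_0$, so $P\equiv0$.

Now \eqref{ft} and \eqref{taylor} show that, for a large constant $C'$,
\[f_r\bigl(\cdot,t_0+C'r^{\beta'}\bigr)>0\quad\text{and}\quad f_r\bigl(\cdot,t_0-C'r^{\beta'}\bigr)\leq-r^{\beta'}\qquad\text{in }B_r.\]
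By (1) and (2), $|\tau-t_0|\leq C'r^{\beta'}$ in $B_{r/2}$. This is $(H_{\beta'})$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{alternative}]
Since $x_0\notin\Sigma^1$, Lemma~\ref{slow} shows that \eqref{fast} holds. By Lemma~\ref{start} we have $(H_\kappa)$, and we can iterate Lemma~\ref{improve}. Each step either increases $\beta$ by $\eta$ or reaches the next integer, so $\beta\to\infty$. The result follows, using \eqref{vw} for the statement on $v$.
\end{proof}

\section{Singular times and proof of Theorem \ref{thm2}}\label{sec-sard}

We need the following Sard-type lemma. Its proof is the density argument of \cite{Bates}.

\begin{lem}\label{sard}
Let $d\geq1$, let $E\subset\R^d$ be bounded, and let $f:E\to\R$ satisfy $|f(x)-f(y)|\leq C|x-y|^2$ for all $x,y\in E$. Then $\HH^{d/2}(f(E))=0$. If $d\geq2$, then also $\HH^{d-2}(f^{-1}(t))=0$ for almost every $t$.
\end{lem}

\begin{proof}
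Extending $f$ by continuity, we may assume that $E$ is compact. Let $x$ be a density point of $E$, and let $N\in\mathbb N$. For small $r$, every point of $E\cap B_r(x)$ can be joined to $x$ by a chain of $N$ steps in $E$, each of length at most $3r/N$. So the oscillation of $f$ on $E\cap B_r(x)$ is at most $Cr^2/N$. Since $N$ is arbitrary, this oscillation is $o(r^2)$.

Fix $\eps\in(0,1)$. By Vitali's theorem, we can cover almost all of $E$ by disjoint balls of radii $r_i\leq\eps$, on which the oscillation $\omega_i$ of $f$ is at most $\eps r_i^2$. We cover the rest by balls with $r_i\leq\eps$ and $\sum r_i^d\leq\eps$; on these, $\omega_i\leq Cr_i^2$. For the resulting cover $\{B^i\}$,
\[\sum_i\omega_i^{d/2}\leq C(\eps^{d/2}+\eps),\qquad\sum_ir_i^{d-2}\omega_i\leq C\eps.\]
The first bound gives $\HH^{d/2}(f(E))=0$.

Let $I_i$ be an interval of length $\omega_i$ containing $f(E\cap B^i)$, and set $n_\eps:=\sum_ir_i^{d-2}\mathbf 1_{I_i}$. The second bound says that $\int n_\eps\leq C\eps$. If $d\geq2$, then $\HH^{d-2}(f^{-1}(t))\leq C\liminf_{j\to\infty}n_{1/j}(t)$, and we conclude by Fatou's lemma.
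\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $\Sigma^1$ and $\Sigma^\infty$ be as in Section~\ref{sec-sing}. In the definition of $\Sigma^1$ it is enough to use countably many circular cones $\mathcal C$ and radii $\rho$. Consider the points that correspond to one pair $(\mathcal C,\rho)$. If $x\neq y$ are two of them and $|x-y|<\rho$, then $x-y\notin\mathcal C\cup(-\mathcal C)$. So these points lie locally on a Lipschitz graph, and $\Sigma^1$ is covered by countably many Lipschitz hypersurfaces.

By Proposition~\ref{alternative}, $\tau-\tau(x_0)$ vanishes to infinite order at each $x_0\in\Sigma^\infty$. Thus, for every $m\in\mathbb N$, the set $\Sigma^\infty$ is a countable union of sets on which $|\tau(x)-\tau(y)|\leq C|x-y|^m$. Hence $\dim_\HH\tau(\Sigma^\infty)\leq n/m$, which proves (a).

By semiconcavity, locally in $U$ we have
\[|\tau(x)-\tau(y)|\leq C|x-y|^2\qquad\text{for }x,y\in\Sigma.\]
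So we can apply Lemma~\ref{sard}, with $d=n-1$, on each Lipschitz piece of $\Sigma^1$. Together with (a), this gives (b) and (c).

Finally, if $n=1$ then $\Sigma^1$ is countable, and if $n=2$ or $n=3$ then (b) applies. In all three cases $\tau(\Sigma)$ has zero Lebesgue measure. The last assertion then follows from Theorem~\ref{thm1}.
\end{proof}

The next argument is in the spirit of the local Hopf lemma of Baouendi and Rothschild \cite{BR}.

\begin{proof}[Proof of Corollary \ref{cor}]
By Theorems~\ref{thm1} and~\ref{thm2}, it suffices to show that $\Gamma_{t_0}\cap\Sigma^\infty=\emptyset$ for every $t_0>0$. Let $x_0\in\Sigma^\infty$ with $\tau(x_0)=t_0$. Then
\[\varphi(x_0)=u(x_0,t_0)\geq\E\varphi(x_0+X_{t_0})>0.\]
So $\varphi$ is analytic near $x_0$, and hence so is $F=-(-\Delta)^s\varphi$. In particular $|\Delta^jF(x_0)|\leq C^{j+1}(2j)!$ for all $j$. On the other hand,
\[\Delta^j|y|^{-n-2s}=\prod_{i=0}^{j-1}(n+2s+2i)(2+2s+2i)\;|y|^{-n-2s-2j}\geq(2j)!\,|y|^{-n-2s-2j}.\]
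Thus \eqref{moments} gives
\[\int v(y,t_0)\,|y-x_0|^{-n-2s-2j}\,dy\leq C^{j+1}\qquad\for al\,j\geq0.\]
Since $v\geq0$, letting $j\to\infty$ shows that $v(\cdot,t_0)$ vanishes near $x_0$. Therefore $x_0\notin\Gamma_{t_0}$.
\end{proof}

\section{The stationary problem and proof of Theorem \ref{thm3}}\label{sec-ell}

Let $n\geq2$, so that $X$ is transient. Set $v_\lambda:=u_\lambda-\varphi+\lambda$ and $\Lambda_\lambda:=\{v_\lambda=0\}$. Fix $R$ with ${\rm supp}\,\varphi\subset B_R$, so that $\Lambda_\lambda\subset B_R$.

The function $u_\lambda(x)$ is the supremum over stopping times of $\E[(\varphi-\lambda)(x+X_\theta);\,\theta<\infty]$. By Dynkin's formula,
\begin{equation}\label{stopell}
v_\lambda(x)=\sup_\theta\bigl\{J_\theta(x)+\lambda\,\Prob(\theta=\infty)\bigr\},
\end{equation}
and the first time at which $x+X$ hits $\Lambda_\lambda$ is optimal.

We shall use the following known result \cite{CRS,FRS23,AR}: if $x_0\in\partial\Lambda_\lambda$ and
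\begin{equation}\label{regular}
\sup_{B_r(x_0)}v_\lambda\geq c\,r^{1+s}\qquad\text{for all small $r$,}
\end{equation}
then $\partial\Lambda_\lambda$ is a $C^\infty$ hypersurface near $x_0$.

\begin{lem}\label{index}
There is a semiconcave function $m:B_R\to\R$ such that $\Lambda_\lambda=\{m\geq\lambda\}$ for every $\lambda>0$. If $m(x_0)=\lambda>0$ and $m$ has a nonzero supergradient at $x_0$, then \eqref{regular} holds.
\end{lem}

\begin{proof}
For a compact set $A\subset B_{2R}\setminus\{0\}$, let $\theta_A$ be the first time at which $X$ hits $A$. By transience, we can fix $R'>2R$ such that, from any point outside $B_{R'}$, the process avoids $B_{2R}$ forever with probability at least $\frac12$. Let $S$ be the exit time from $B_{R'}$.

Applying Dynkin's formula to a nonnegative bump function supported outside $\overline{B_{R'}}$, we get
\begin{equation}\label{escape}
\Prob(\theta_A=\infty)\geq\tfrac12\,\Prob(S<\theta_A)\geq c\,\E\min\{\theta_A,S\}>0,
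\end{equation}
with $c$ independent of $A$. The function $\omega(y):=(1+|y|)^{-n-2s}$ has a bounded Green potential, by \eqref{heat}. Hence
\[\E\int_0^{\theta_A}\omega(X_q)\,dq\leq\E\min\{\theta_A,S\}+C\,\Prob(S<\theta_A)\leq C\,\Prob(\theta_A=\infty).\]
By \eqref{F}, the functions
\[g_A(x):=-\frac{J_{\theta_A}(x)}{\Prob(\theta_A=\infty)}\]
are therefore bounded in $C^2(B_R)$, uniformly in $A$. So $m:=\inf_Ag_A$ is semiconcave.

If $x\in\Lambda_\lambda$, then \eqref{stopell} gives $g_A(x)\geq\lambda$ for all $A$. If $x\in B_R\setminus\Lambda_\lambda$, the choice $A=\Lambda_\lambda-x$ gives $g_A(x)<\lambda$. Thus $\Lambda_\lambda=\{m\geq\lambda\}$.

Now let $p\neq0$ be a supergradient at $x_0$. For small $r$, set
\[x_r:=x_0-rp/|p|,\qquad\mu:=\lambda-r|p|/2.\]
By semiconcavity, $\{m<\mu\}$ contains a ball $B\subset B_R$ of radius independent of $r$, with $x_r\in B$ and ${\rm dist}(x_r,\partial B)\geq cr$. Since $L(1-|x|^2)_+^s$ is constant in $B_1$, the expected exit time of $x_r+X$ from $B$ is at least $cr^s$. We use in \eqref{stopell} the rule $\theta_A$ with $A=\Lambda_\mu-x_r$, which is optimal for $\mu$. By \eqref{escape},
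\[v_\lambda(x_r)\geq v_\mu(x_r)+(\lambda-\mu)\,\Prob(\theta_A=\infty)\geq c\,r^{1+s}.\qedhere\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
We have $\partial\Lambda_\lambda\subset\{m=\lambda\}$, and $m$ is Lipschitz. By the coarea formula, $\HH^{n-1}(\partial\Lambda_\lambda)<\infty$ for almost every $\lambda>0$.

Let $E\subset B_R$ be the relatively closed set of points where $0$ is a supergradient of $m$. By Lemma~\ref{index}, $\partial\Lambda_\lambda$ is smooth outside $E$. By semiconcavity, $|m(x)-m(y)|\leq C|x-y|^2$ for $x,y\in E$. Lemma~\ref{sard}, with $d=n$, then gives $\HH^{n-2}(E\cap\{m=\lambda\})=0$ for almost every $\lambda$. When $n=2$ this set is empty, and $\partial\Lambda_\lambda$ is a compact smooth one-dimensional manifold.
\end{proof}

\end{document}
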